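\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\var}{var}
\def\O{\mathcal O}\def\M{\mathcal M}\def\G{\mathcal G}
\def\T{\mathcal T}\def\R{\mathcal R}\def\SS{\mathcal S}
\def\bv{\mathbf v}\def\bw{\mathbf w}

\title[Sharp fractal Weyl laws]{Sharp fractal Weyl laws and\\ the temporal dimension of the trapped set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On an even asymptotically hyperbolic manifold with hyperbolic trapped set, we bound the number of resonances in strips by a power determined by the temporal distance function of the flow. This power never exceeds the Minkowski exponent of Datchev--Dyatlov and can be strictly smaller. We prove matching lower bounds for a family of examples. It contains surfaces with fractal trapped set which obey the fractal Weyl law up to constants, and manifolds of every higher dimension for which the Minkowski exponent is not the true one.
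\end{abstract}

\maketitle
\addtocounter{section}{1}

Let $(M,g)$ be an even asymptotically hyperbolic manifold of dimension $n\ge2$. Thus $M$ is the interior of a compact manifold with boundary, near which $g=(d\tilde x^2+g_1)/\tilde x^2$, with $\tilde x$ a boundary defining function and $g_1$ a family of metrics on the boundary smooth in $\tilde x^2$. The \emph{resonances} are the poles of the continuation of $(\Delta_g-(n-1)^2/4-\lambda^2)^{-1}$ from $\Imag\lambda\gg1$, counted with the rank of the residue. Let $\mathcal N(T,R)$ be their number in the disk $|\lambda-T|\le R$.

The trapped set $K\subset S^*M$ is the union of the bounded orbits of the geodesic flow $\varphi_t$. We always assume that it is uniformly hyperbolic. If its upper Minkowski dimension is $2\nu_0+1$, the main theorem of Datchev--Dyatlov \cite{DD} gives, for every $R$,
\begin{equation}\label{e:dd}
\mathcal N(T,R)=\O(T^\nu),\qquad \nu>\nu_0.
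\end{equation}
It also allows $\nu=\nu_0$ when the dimension is \emph{pure}, that is, when $K$ is covered by $\O(r^{-2\nu_0-1})$ balls of radius $r$. The fractal Weyl conjecture \cite{LSZ,No} predicts that $\nu_0$ is the true exponent when $R$ is large.

We improve the exponent in \eqref{e:dd}, and show by examples that the new exponent is attained. For surfaces the examples give the following.

\begin{theo}\label{t:surface}
For every sufficiently small $\nu>0$ there is an even asymptotically hyperbolic surface, with hyperbolic trapped set of pure dimension $2\nu+1$, such that for each large $R$ there is $C$ with
\[
C^{-1}T^{1+\nu}\le\#\{\text{resonances with }|\Real\lambda|\le T,\ \Imag\lambda\ge-R\}\le CT^{1+\nu}
\]
for all large $T$.
\end{theo}

To state the general bound, take a small hypersurface $\Sigma\subset S^*M$ transversal to the flow. The local weak unstable and stable manifolds of points of $K$ cut $\Sigma$ in Lagrangian \emph{leaves}. Since $K$ is locally maximal, it has local product structure \cite{KH}. Each point of $K\cap\Sigma$ therefore has small neighborhoods in $K\cap\Sigma$ of the form $X\times Y$, where $X$ and $Y$ are sets of unstable and stable leaves and a pair of leaves stands for its point of intersection.

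Leaves $u,u'\in X$ and $s,s'\in Y$ bound a quadrilateral. Its signed symplectic area $\Theta(u,u';s,s')$ is the \emph{temporal distance}. By Stokes' formula it equals the time shift obtained by going around the quadrilateral along strong stable and unstable manifolds; see \cite{Li}.

Call $X'\times Y'\subset X\times Y$ an \emph{$h$-rectangle} if $|\Theta|\le h$ on it. The \emph{temporal dimension} $\nu_*$ is the infimum of those $\nu$ for which each point of $K$ has a product neighborhood admitting, as $h\to0$, a partition into $\O(h^{-\nu})$ $h$-rectangles. Unlike $\nu_0$, it is invariant under time preserving topological conjugacies of the flow on $K$.

\begin{theo}[Main theorem]\label{t:upper}
We have $\nu_*\le\nu_0$, and $\mathcal N(T,R)=\O(T^\nu)$ for all $R>0$ and $\nu>\nu_*$.
\end{theo}

\begin{theo}\label{t:lower}
For each $n\ge2$ there is $\bar\nu>0$ with the following property. Let $0<\nu\le\nu_0\le\bar\nu$, with $\nu=\nu_0$ if $n=2$. Then $\mathbb S^1\times\mathbb R^{n-1}$ has an even asymptotically hyperbolic metric, of curvature $-1$ outside a compact set, such that:
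\begin{enumerate}
\item $K$ is hyperbolic, has dense periodic orbits, has pure dimension $2\nu_0+1$, and has temporal dimension $\nu_*=\nu$;
\item for some $c,c',R>0$ and all large integers $k$,
\[
\mathcal N(T,R)\ge c'T^\nu\qquad\text{when }c\,3^{k/\nu}\le T\le2c\,3^{k/\nu}.
\]
\end{enumerate}
\end{theo}

Summing over disks, Theorem~\ref{t:surface} follows from Theorem~\ref{t:lower} and \eqref{e:dd}. Likewise, by Theorem~\ref{t:upper}, each manifold in Theorem~\ref{t:lower} has $T^{1+\nu+o(1)}$ resonances with $|\Real\lambda|\le T$ in every sufficiently deep strip. For $n\ge3$ the true exponent can thus be any number in $(0,\nu_0]$, and the fractal Weyl conjecture fails in the class considered in \cite{DD}.

Bounds by the Minkowski dimension go back to Sj\"ostrand \cite{Sj}; see also \cite{GLZ,SZ,NSZ2}. Since \cite{DD}, smaller exponents have been found for hyperbolic quotients by Naud \cite{Na}, Dyatlov \cite{Dy2}, Soares \cite{So1,So2} and Cunningham \cite{Cu}, and for planar obstacles by Vacossin \cite{Vac}. Those gains occur at depths less than half the classical decay rate, whereas Theorem~\ref{t:upper} applies at every depth. Bony--Fujii\'e--Ramond--Zerzeri \cite{BFRZ} gave semiclassical operators for which the Minkowski bound is not sharp. In their main example the trapped set consists of hyperbolic fixed points and trajectories joining them. Ours are recurrent and uniformly hyperbolic.

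Sharp lower bounds were known with integer exponents, for instance for one closed orbit \cite{GS} and for smooth normally hyperbolic trapping \cite{Dy1}. The lower bounds of Jakobson--Naud \cite{JN} for hyperbolic surfaces do not match the upper bound. Nonnenmacher--Zworski \cite{NZ1} proved a fractal Weyl law for a matrix model, the Walsh quantized baker's map. As far as we know, Theorem~\ref{t:surface} is the first two-sided law with fractional exponent for a Laplacian with hyperbolic trapping.

We do not settle the conjecture in constant curvature, and claim no improvement there. Our examples have thin trapped sets and curvature of both signs. Theorem~\ref{t:upper} omits the endpoint $\nu=\nu_*$, and we do not know whether $\nu_*$ is always the true exponent.

\subsection*{Outline of the proofs}
We reduce to an operator $\M$ quantizing the Poincar\'e maps near $K$. It is a variant of the monodromy operator of \cite{NSZ1} which does not need totally disconnected sections. As in \cite{NZ2}, logarithmically many applications of $\M$ produce Lagrangian states on unstable leaves, and its transpose produces states on stable leaves. The phase of the pairing of two such states has mixed difference $\Theta/h$. We show that on an $h^{1+\varepsilon}$-rectangle of small diameter the pairing has bounded rank, up to any given power of $h$. A determinant argument like that of \cite{Dy2} then gives Theorem~\ref{t:upper}.

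For the lower bound we build a horseshoe whose three branches contract angles by exactly $\theta=3^{-1/\nu}$. When $h$ is comparable to $\theta^k$, the operator $\M$ has a dominant part of rank $2\cdot3^{k+1}$. Up to a permutation this part consists of uniformly invertible $3\times3$ blocks, much as in the Walsh model \cite{NZ1}. The remainder is small in a suitable norm, so all the eigenvalues of the dominant part survive.

\subsection*{Structure of the paper}
\begin{itemize}
\item In \S\ref{s:proof} we deduce Theorems~\ref{t:upper} and~\ref{t:lower} from two lemmas.
\item In \S\ref{s:prelim} we study iterated Lagrangian states and compare $\nu_*$ with $\nu_0$.
\item In \S\ref{s:reduce} we construct $\M$, and in \S\ref{s:rank} we prove the first lemma.
\item In \S\ref{s:examples} we construct the examples, and in \S\ref{s:main} we prove the second lemma.
\end{itemize}

\section{Proof of Theorems~\ref{t:upper} and~\ref{t:lower}}\label{s:proof}

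We use the semiclassical calculus of \cite{Zw}. Put $d=n-1$, $h=1/T$,
\[
P=\tfrac12\big(h^2(\Delta_g-d^2/4)-1\big),\qquad h^2\lambda^2=1+2hz.
\]
Then $\lambda=T+z+\O(h)$, and resonances are poles of $\R(z)=(P-hz)^{-1}$. Throughout, $z$ lies in a fixed disk, operators are holomorphic in $z$ unless they are inverses, and $h$ is small. We use the following estimate of Vasy \cite[Theorems~4.8, 4.9 and \S5]{Va}. The addition of an absorbing term is explained in \cite[\S3.5]{Va} and \cite[\S2.4]{Dy2}.

\begin{lemm}\label{l:vasy}
Let $W\in C_0^\infty(M)$ be nonnegative, and positive on the projection of $K$. Then $\R_W=(P-hz-iW)^{-1}:L^2_{\rm comp}\to H^2_{\rm loc}$ continues holomorphically from $\Imag z>0$ to the disk, and is $\O(h^{-1})$ on $L^2$ between compact sets. Let $B_1,B_2$ be compactly supported pseudodifferential operators, with $B_2$ compactly microlocalized. If $\WF(B_1)$ misses $\WF(B_2)$ and the forward flowout of $\WF(B_2)\cap S^*M$, then $B_1\R_WB_2=\O(h^\infty)$.
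\end{lemm}

Let $\T(z)=1+iW\R_W(z)$ act on $L^2(\mathcal C)$, where the compact set $\mathcal C\subset M$ contains all supports occurring below. Then $\R=\R_W\T^{-1}$ on $L^2(\mathcal C)$, and $\R=\R_W-i\R W\R_W$.

The \emph{degree} of a pole of a meromorphic family $G$ is the dimension of the space of principal parts of $G(z)f(z)$, with $f$ holomorphic. Multiplication by holomorphic families does not increase it, and multiplication on the left by an injective one preserves it. For $\R$ it is the multiplicity of the resonance. For $(1-\mathcal K)^{-1}$, with $\mathcal K$ of trace class, it is the order of vanishing of $\det(1-\mathcal K)$; see \cite[Appendix~C]{DZ}. By the two identities above, resonances with multiplicity are the poles of $\T^{-1}$ with degree.

\begin{lemm}\label{l:upper}
Let $\nu>\nu_*$. There is $z_0$ such that, on any disk containing $z_0$, we can write $\T Z=1-\mathcal K$ with $\|\mathcal K\|\le h^{-C}$ and $\|\mathcal K(z_0)\|_{\rm tr}\le1/2$. Each $\mathcal K(z)$ is the sum of an operator of rank $\O(h^{-\nu})$ and one of trace norm at most $1$.
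\end{lemm}

\begin{lemm}[Main lemma]\label{l:main}
There is $C_0=C_0(n)$ such that for each $R_0$ the following holds if $\bar\nu$ is small enough. For $\nu,\nu_0$ as in Theorem~\ref{t:lower} there is a metric with the geometric properties stated there, except that we assert only $\nu_*\le\nu$. There are also $c>0$ and $z_1\in\mathbb C$ such that, for large $k$ and $c\,3^{k/\nu}\le h^{-1}\le2c\,3^{k/\nu}$, there is a matrix $D$ of size $d_k=2\cdot3^{k+1}$, holomorphic in $\zeta=101(z-z_1)$ for $|\zeta|\le R_0$, with these properties:
\begin{enumerate}
\item the eigenvalues of $1-D$ have moduli in $[C_0^{-1}e^{-\Imag\zeta},C_0e^{-\Imag\zeta}]$;
\item a zero of $\det D$ of order $m$ is a resonance of multiplicity at least $m$.
\end{enumerate}
\end{lemm}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
By Lemma~\ref{l:upper} and Weyl's inequality, $\log|\det(1-\mathcal K)|\le Ch^{-\nu}\log(1/h)$, while $|\det(1-\mathcal K(z_0))|\ge e^{-1}$. Jensen's formula gives $\O(h^{-\nu}\log(1/h))$ zeros in any fixed disk. They include the resonances, since $\T^{-1}=Z(1-\mathcal K)^{-1}$. Decreasing $\nu$ absorbs the logarithm. The inequality $\nu_*\le\nu_0$ is Lemma~\ref{l:compare}.
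\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Put $v=d_k^{-1}\log|\det D|$ and $v_0=\max(0,-\Imag\zeta)$. Constants here depend only on $C_0$. By (1), $v\le v_0+C$ everywhere, and $v\ge v_0-C$ where $|\Imag\zeta|\ge C$. The remaining band is covered by disks of radius $3C$ centered on $\Imag\zeta=C$. The submean inequality bounds the integral of $|v|$ over each of them. Hence, for large $R_0$,
\[
\int_{|\zeta|\le R_0/2}|v-v_0|\le CR_0^2.
\]
Fix a nonnegative $\varphi\in C_0^\infty(\{|\zeta|<1/2\})$ with $\varphi(0)>0$. Since $\Delta v_0$ is Lebesgue measure on $\mathbb R$,
\[
\frac1{d_k}\sum_{\det D(\zeta)=0}\varphi(\zeta/R_0)
=\frac1{2\pi}\int v\,\Delta\big(\varphi(\cdot/R_0)\big)
=\frac{R_0}{2\pi}\int_{\mathbb R}\varphi+\O(1).
\]
Fix $R_0$ so that this exceeds $1$. Then (2) gives the lower bound. Together with Theorem~\ref{t:upper}, it forces $\nu_*\ge\nu$.
\end{proof}

\section{Semiclassical preliminaries}\label{s:prelim}

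\subsection{Iteration of Lagrangian states}
Let $B\subset\mathbb R^d$ be a closed ball centered at $0$. Fix $\chi\in C_0^\infty(\frac12B)$ equal to $1$ near $\frac14B$, and $0<\gamma\le1/20$.

A \emph{contracting system} is a finite directed graph, with edges into and out of each vertex, together with a canonical transformation $(\partial_\eta S_e,\eta)\mapsto(x,\partial_xS_e)$ for each edge $e$. We require that $\nabla S_e$ map $B\times B$ into its interior and that each $d\times d$ block of $\nabla^2S_e$ have norm at most $\gamma$. Given classical symbols $b_e=b_e^0+\O(h)$, put
\begin{equation}\label{e:fio}
\M_eg(x)=(2\pi h)^{-d}\iint e^{i(S_e(x,\eta)-y\cdot\eta)/h}b_e(x,\eta)\chi(\eta)\chi(y)g(y)\,dy\,d\eta,\quad x\in B.
\end{equation}
These are the blocks of an operator $\M$ on a sum of copies of $L^2(B)$, one for each vertex. It has norm $\O(1)$ and trace norm $\O(h^{-C})$. For a path $\bw$, let $\M_\bw$ be the product along it.

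Call a real $\phi\in C^\infty(B)$ \emph{admissible} if $\nabla\phi(B)\subset B$ and $\|\nabla^2\phi\|\le2\gamma$. By the contraction principle, the equations
\begin{equation}\label{e:crit}
y=\partial_\eta S_e(x,\eta),\qquad\eta=\nabla\phi(y)
\end{equation}
have a unique solution $y(x),\eta(x)$, and $\|\nabla y\|\le2\gamma$. Let $\G_e\phi(x)$ be the corresponding critical value of $S_e(x,\eta)-y\cdot\eta+\phi(y)$. Put
\[
\mathcal A_e^0f=\beta\cdot(f\circ y),\qquad
\beta=b_e^0(x,\eta)\chi(\eta)\chi(y)\,|\det(1-\partial_\eta^2S_e\,\nabla^2\phi)|^{-1/2}.
\]
Define $\G_\bw$ and $\mathcal A_\bw^0$ by iteration. An operator on $C^\infty(B)$ is called $\O(c)$ if for each $m$ there is $m'$ such that its norm from $C^{m'}$ to $C^m$ is at most $C_mc$. The next lemma is a version of \cite[Propositions~4.1 and~5.1]{NZ2}.

\begin{lemm}\label{l:wkb}
Let $\phi$ range over admissible phases with gradients bounded in $C^\infty$, and let $\bw$ have length $N$.
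\begin{enumerate}
\item The phases $\G_\bw\phi$ are admissible, with gradients bounded in $C^\infty$ uniformly in $\bw$. For two choices of $\phi$ these gradients differ by $\O((2\gamma)^N)$ in $C^0$ and by $\O((2\gamma)^{N/2})$ in $C^\infty$.
\item If $N=\O(\log(1/h))$ and $C_1>\max(1,\sup|\beta|)$, then
\[
\M_\bw(e^{i\phi/h}f)=e^{i\G_\bw\phi/h}\mathcal A_\bw f,\qquad
\mathcal A_\bw^0=\O(C_1^N),\quad\mathcal A_\bw=\mathcal A_\bw^0+\O(hC_1^N).
\]
\end{enumerate}
\end{lemm}

\begin{proof}
We have $\nabla\G_e\phi=\partial_xS_e(x,\eta(x))$. With \eqref{e:crit}, this shows that $\G_e$ preserves admissibility and contracts the $C^0$ distance between gradients by the factor $2\gamma$. Differentiating $m\ge2$ times gives $\|\nabla^{m+1}\G_e\phi\|\le\frac12\|\nabla^{m+1}\phi\|+C$, where $C$ depends on lower derivatives of $\phi$. Induction on $m$ and interpolation prove (1).

Similarly, $\|\nabla^m\mathcal A_e^0f\|\le\sup|\beta|\,\|\nabla^mf\|+C_m\|f\|_{C^{m-1}}$, which gives the bound on $\mathcal A_\bw^0$. By stationary phase, $\mathcal A_e=\mathcal A_e^0+h\mathcal A_e^1$ with $\mathcal A_e^1=\O(1)$. Expand the product $\mathcal A_\bw$ from the right, stopping once $J$ factors $h\mathcal A_e^1$ have appeared. The terms with $j<J$ such factors add up to $\O(h^jC_1^N)$. In the other terms the unexpanded product is $\O(h^{-C-m})$ from $C^0$ to $C^m$, by the $L^2$ bound on $\M$. They are negligible for large $J$.
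\end{proof}

\subsection{Leaves and temporal distance}
Suppose the transformations of the system are Poincar\'e maps between sections of $\varphi_t$. A \emph{past} $u$ is a path infinite to the left. By Lemma~\ref{l:wkb} it determines a limiting phase $\phi_u$, up to a constant.

Exchanging $x$ and $\eta$ and reversing the edges preserves our definitions. So there is a transposed graph transform $\G_e^t$, acting on phases $\psi(\eta)$, and Lemma~\ref{l:wkb} holds for it. In particular each \emph{future} $s$ determines a phase $\psi_s$.

The graphs $\xi=\nabla\phi_u(x)$ and $x=\nabla\psi_s(\xi)$ meet in one point. Its orbit follows $us$, so it lies in $K$, and the two graphs are its unstable and stable leaves. Let $\Phi(\phi,\psi)$ be the critical value of $\phi(y)-y\cdot\xi+\psi(\xi)$. Then
\begin{gather}
\Phi(\G_e\phi,\psi)=\Phi(\phi,\G_e^t\psi),\label{e:adj}\\
\Phi(\phi_u,\psi_s)-\Phi(\phi_{u'},\psi_s)-\Phi(\phi_u,\psi_{s'})+\Phi(\phi_{u'},\psi_{s'})=\Theta(u,u';s,s').\label{e:area}
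\end{gather}
Both sides of \eqref{e:adj} are the critical value of the same function. To get \eqref{e:area}, integrate $\xi\,dx$ around the suitably oriented quadrilateral. This form is $d\phi$ on the unstable sides and $d(x\cdot\xi-\psi)$ on the stable ones.

\begin{lemm}\label{l:compare}
$\nu_*\le\nu_0$.
\end{lemm}

\begin{proof}
Fix a point of $K$ and a small $\gamma$. Take Darboux coordinates on a section whose axes are tangent to the leaves at that point. On a small product neighborhood the leaves are graphs $\xi=\xi_u(x)$ and $x=x_s(\xi)$ of slope at most $\gamma$.

Suppose a rectangle lies in the ball of radius $r$ about $(x_0,\xi_0)$. Sort its leaves by the cube of a grid of mesh $\gamma r$ which contains $\xi_u(x_0)$, respectively $x_s(\xi_0)$. This partitions it into rectangles lying in balls of radius $C\gamma r$, and any ball of that radius meets at most $C'$ of them. Here $C,C'$ depend only on $d$.

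After $m$ steps the rectangles lie in balls of radius $r_m=(C\gamma)^mr_0$, and any such ball meets at most $(C')^m$ of them. Their number is therefore $\O((C')^mr_m^{-2\nu})$ for $\nu>\nu_0$. On each of them $\Theta=\O(r_m^2)$. Hence $\nu_*\le\nu_0+\log C'/(2|\log(C\gamma)|)$, and we let $\gamma\to0$.
\end{proof}

\section{Reduction to the trapped set}\label{s:reduce}

Let $\Gamma_-\subset S^*M$ be the set of points with bounded forward orbit. For polynomially bounded operators with values in $L^2(\mathcal C)$, write $Y_1\equiv Y_2$ if $Y_1-Y_2=\T Z+\O(h^\infty)$ with $Z$ polynomially bounded. For $u$ supported in $\mathcal C$ we have $(P-hz)u=\T(P-hz-iW)u$. So compactly supported approximate solutions give such relations. We obtain three rules.
\begin{enumerate}
\item[(a)] $1\equiv-iW\R_W$.
\item[(b)] If $Y$ is compactly microlocalized and $t$ is fixed, then $Y\equiv e^{-it(P-hz)/h}Y$, by Duhamel's formula. A harmless spatial cutoff is understood.
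\item[(c)] If $Y$ is microlocalized away from $\Gamma_-$, then $Y\equiv0$.
\end{enumerate}
For (c), use an elliptic parametrix away from $S^*M$. Near $S^*M$, use (b) to move $Y$ to points whose forward orbits miss $\supp W$. Then apply (a) and Lemma~\ref{l:vasy}.

A \emph{box} is a system of canonical coordinates $(t,\tau,x,\xi)$ near $\{|t|\le2t_1,\ \tau=0,\ x,\xi\in B\}$ in which the principal symbol of $P$ is $\tau$. On box $j$ there is a microlocally unitary Fourier integral operator $U_j$ conjugating $P$ to $hD_t$. This is \cite[Theorem~12.3]{Zw}, whose proof applies to any such contractible flow box. Take $\chi_1\in C_0^\infty((-t_1/4,t_1/4))$ of integral $1$, and put
\[
E_jg=U_j^{-1}\big(\chi_1(t)e^{izt}\chi(hD_x)\chi(x)g\big),\qquad
F_jf=\int e^{-izt}(U_jf)(t,\cdot)\,dt\Big|_B.
\]
\begin{enumerate}
\item[(d)] Suppose $Y$ is microlocalized in the part $|t|<t_1$ of box $j$, and its wavefront set meets $\Gamma_-$ only where $x,\xi\in\frac14B$. Then $Y\equiv E_jF_jY$.
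\end{enumerate}
Indeed, by (c) and the flow invariance of $\Gamma_-$, we may assume that $\chi(x)\chi(\xi)=1$ near the wavefront set. Then $f=U_j(Y-E_jF_jY)$ satisfies $\int e^{-izt}f\,dt=\O(h^\infty)$. So $(hD_t-hz)u=f$ has an approximate solution supported in $|t|<t_1$.

\begin{lemm}\label{l:monodromy}
There is a contracting system of Poincar\'e maps between arbitrarily small sections centered on $K$, and there are polynomially bounded operators $E,A$, such that
\begin{equation}\label{e:monodromy}
1\equiv EA,\qquad E\equiv E\M.
\end{equation}
For $\Imag z\ge0$ we have $\|\M\|\le Ce^{-\Imag z}+\O(h)$, with $C$ independent of the disk.
\end{lemm}

\begin{proof}
Let $B$ have radius $10r$, and let $t_1=r$. At each point of $K$ choose a box centered there, whose $x$ and $\xi$ axes are tangent to the unstable and stable leaves. These charts can be taken uniformly smooth and of size independent of $r$. Choose finitely many such that the sets $|t|,|\tau|,|x|,|\xi|<r$ cover the $cr$-neighborhood of $K$, with $c>0$ independent of $r$. Let $\Pi_j$ be subordinate cutoffs with $\sum\Pi_j=1$ microlocally on the $cr/2$-neighborhood.

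Near $K$, the set $\Gamma_-$ is a union of local stable manifolds. There, local product structure gives $\operatorname{dist}(\varphi_t\rho,K)\le Ce^{-t/C}\operatorname{dist}(\rho,K)$ for $t\ge0$. Fix a large $t_0$, independent of $r$, and put $V=e^{-it_0(P-hz)/h}$. Then $(1-\sum\Pi_i)VE_j$ is microlocalized away from $\Gamma_-$. By (b)--(d),
\[
E_j\equiv\sum_iE_i\,F_i\Pi_iVE_j.
\]

Draw an edge from $j$ to $i$ if $\varphi_{t_0}$ takes some point with $|t|,|x|,|\xi|\le5r$ in box $j$ to such a point in box $i$. Every vertex has edges in both directions, since the boxes cover $K$. For $t_0$ large and then $r$ small, the Poincar\'e map of an edge is $C^1$ close to an affine map which strongly expands $x$ and contracts $\xi$. It therefore has a generating function on $B\times B$ with Hessian blocks of norm at most $1/20$ and with $|\partial_xS_e|,|\partial_\eta S_e|\le7r$.

The operator $U_i\Pi_iVU_j^{-1}$ has a generating function $t\tau+S(x,\eta,\tau)$ with $S|_{\tau=0}=S_e$. Stationary phase in the time and energy variables shows that $F_i\Pi_iVE_j$ has the form \eqref{e:fio}, up to $\O(h^\infty)$. If $T_e$ is the transition time between the sections, then
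\begin{equation}\label{e:symbol}
|b_e^0|=|\det\partial_x\partial_\eta S_e|^{1/2}e^{-T_e\Imag z}
\end{equation}
where $\Pi_i=1$ along the flow. In general there is an additional bounded factor independent of $z$. Since $T_e\ge1$, this proves the norm bound, and $E\equiv E\M$ with $E=(E_j)$.

Finally, every point of $\Gamma_-$ flows into the region where (d) applies. Use (a), a microlocal partition of unity over $\supp W$, and (b)--(d). This gives $1\equiv EA$.
\end{proof}

\section{Approximation by finite rank operators}\label{s:rank}

We prove Lemma~\ref{l:upper}. Fix $\nu'\in(\nu_*,\nu)$, and finitely many product neighborhoods as in the definition of $\nu_*$, with exponent $\nu'$, whose short flowouts cover $K$. Take the sections in Lemma~\ref{l:monodromy} so small that the leaves of each belong, after projection along the flow, to one of these neighborhoods.

Choose $z_0$ with $\|\M(z_0)\|\le1/e$. Let $N=\lceil C_2\log(1/h)\rceil$ with $C_2$ large. Iterating \eqref{e:monodromy} and removing the $\O(h^\infty)$ error by a Neumann series gives
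\[
\T Z=1-\mathcal K,\qquad\mathcal K=E\M^{2N+1}A',\qquad A'=A+\O(h^\infty).
\]
The norm bounds of Lemma~\ref{l:upper} follow. One factor $\M$ has trace norm $\O(h^{-C})$, so it remains to prove the following.

\begin{lemm}
For every $J$, the operator $\M^{2N}$ is within $\O(h^J)$ of one of rank $\O(h^{-\nu})$.
\end{lemm}

\begin{proof}
Let $\bw$ and $\bw'$ have length $N$, with $\bw$ ending and $\bw'$ starting at a given vertex. Apply Lemma~\ref{l:wkb} to $\bw$ and its transposed form to $\bw'$. We get
\begin{gather*}
\M_{\bw'}\M_\bw g(x)=(2\pi h)^{-d}\int\mathsf k\,\chi(\eta)\widehat{\chi g}(\eta/h)\,d\eta,\\
\mathsf k=(2\pi h)^{-d}\iint e^{i(\phi(y)-y\cdot\xi+\psi(\xi))/h}f(y)f'(\xi)\chi(y)\chi(\xi)\,dy\,d\xi.
\end{gather*}
Here $\phi,f$ depend only on the first index $(\bw,\eta)$, and $\psi,f'$ only on the second index $(\bw',x)$. All derivatives of $f,f'$ are $\O(h^{-C})$, with a single $C$.

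Extend each $\bw$ to a past and each $\bw'$ to a future. A partition into $h^{1+\varepsilon}$-rectangles then partitions the pairs of indices into product sets. Refine it by fixing the last $\lceil\varepsilon\log(1/h)\rceil$ edges of $\bw$ and as many first edges of $\bw'$. We obtain $\O(h^{-\nu'(1+\varepsilon)-C\varepsilon})$ product sets, called \emph{cells}. For small $\varepsilon$ this number is $\O(h^{-\nu})$.

Fix a cell, and let $\phi_0,\psi_0$ be the phases at one of its elements. By Lemma~\ref{l:wkb}(1), $\nabla(\phi-\phi_0)$ and $\nabla(\psi-\psi_0)$ are $\O(h^\varepsilon)$ in $C^1$ on the cell. The gradients are also within $\O(h^2)$ of those of the chosen leaves. So \eqref{e:area} gives
\begin{equation}\label{e:mixed}
\Omega:=h^{-1}\big(\Phi(\phi,\psi)-\Phi(\phi_0,\psi)-\Phi(\phi,\psi_0)+\Phi(\phi_0,\psi_0)\big)=\O(h^\varepsilon).
\end{equation}

Call a function on the cell \emph{tame} if it is polynomially bounded and, for each $J$, is uniformly within $\O(h^J)$ of a sum of $C_J$ products of a function of the first index and a function of the second. Constants must not depend on $h$ or on the cell. Tame functions form an algebra. Taylor's formula gives one further rule. Let $\rho=\rho_0+\O(h^\varepsilon)$ be a tame vector, with $\rho_0$ constant. Let $F$ be smooth, depend on only one index, and have all derivatives $\O(h^{-C})$. Then $F(\rho)$ is tame.

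The critical point $\rho=(y,\xi)$ is the zero of $H(y,\xi)=(\nabla\phi(y)-\xi,\nabla\psi(\xi)-y)$. Let $H_0,\rho_0$ correspond to $\phi_0,\psi_0$. The iteration
\[
\rho_{l+1}=\rho_l-dH_0(\rho_0)^{-1}H(\rho_l)
\]
produces tame vectors with $\rho_l=\rho+\O(h^{(l+1)\varepsilon})$. Hence $\rho$ is tame. So are the values at $\rho$ of all derivatives of the phases and amplitudes, and so is $\Phi(\phi,\psi)$. The Hessian at $\rho$ is within $\O(h^\varepsilon)$ of a constant, uniformly invertible matrix. Thus its inverse and the powers of its determinant are tame as well.

The stationary phase expansion now shows that $e^{-i\Phi(\phi,\psi)/h}\mathsf k$ is tame. By \eqref{e:mixed}, $e^{i\Omega}$ is tame. It differs from $e^{i\Phi(\phi,\psi)/h}$ by unimodular factors depending on one index each. Therefore $\mathsf k$ is tame.

Each cell thus contributes an operator of bounded rank, up to any given power of $h$. There are only polynomially many paths, so we can sum over the cells.
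\end{proof}

\section{Construction of the examples}\label{s:examples}

Put $\theta=3^{-1/\nu}$ and $\theta_1=3^{-1/(2\nu_0-\nu)}\ge\theta$. Both are small when $\bar\nu$ is small. After fixing them we choose a small $\delta$, and then a small $\epsilon$. Constants in $\O(\theta)$ and $\O(\theta_1)$ depend only on $n$.

\subsection{An exact telescope}
We need a metric which multiplies angles by an exact constant. Two lenses do this to first order. We remove the error by Abel inversion, as in the design of Luneburg lenses \cite{Lu}.

\begin{lemm}\label{l:telescope}
Let $0<|\sigma|<1/2$. Near the axis $x=0$ of $\mathbb R^2_{t,x}$ there is a metric
\[
dx^2+\big(1+\Lambda(t)x^2+\O(x^3)\big)dt^2,
\]
Euclidean for $t$ outside a compact subset of $(0,1+\delta)$, with the following property. A geodesic close to the axis which enters at angle $\alpha$ to it leaves at angle exactly $\sigma\alpha$.

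The function $\Lambda$ is supported within $\delta$ of $\{0,\frac12,1\}$, and $\sigma\Lambda\ge0$ on $(0,\delta)$. As $\delta\to0$ it is bounded in $L^1$ and converges weakly to the point masses $\sigma^{-1}-1$ at $0$ and $\sigma-1$ at $1$.
\end{lemm}

\begin{proof}
Take the continuous function equal to $1$ for $t\le0$, to $\sigma^{-1}$ for $t\ge1$, and linear in between. Convolve it with a bump supported in $(0,\delta/2)$ to get $Y$. Put $\Lambda=Y''/Y$, taken to be $0$ where $Y''=0$. This $\Lambda$ has the stated properties.

Let $f''=\Lambda f$, with $f=t-\frac12$ near $t=\frac12$. For small $\delta$, $f$ does not vanish on $\supp\Lambda$. The Wronskian of $Y$ and $f$ is a nonzero constant, so the slopes of $f$ at $\pm\infty$ satisfy $f'_+=\sigma f'_-\ne0$.

Use signed polar coordinates $(r,\vartheta)$ about $O=(\frac12,0)$. Continue the flat metric near the middle of the axis across $\supp\Lambda$ as $dr^2+f(\frac12+r)^2d\vartheta^2$. Beyond that it is flat, and we continue it flatly. The curvature on the axis is $-\Lambda$, so Fermi coordinates give the required form.

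The Killing field $\partial_\vartheta$ extends to the two flat ends as a rotation, with angular speeds $f'_\pm$. Passage through the lenses commutes with its flow and preserves the Clairaut integral $m$. The exit angle is therefore $\sigma\alpha+A(m)$ for a smooth function $A$. By reflection symmetry $A$ is odd. Also $A'(0)=0$, since the Jacobi field $Y$ is constant at both ends.

Near $O$, change the metric to $(1+r^2b(r))^2dr^2+r^2d\vartheta^2$, with $b$ even and compactly supported. This is smooth at $O$. By Clairaut's relation it rotates the outgoing ray about $O$ through the angle
\[
2m\int_{|m|}^\infty\frac{b(r)\,r\,dr}{\sqrt{r^2-m^2}}=m\int_{\mathbb R}b\big(\sqrt{m^2+l^2}\big)\,dl.
\]
The Abel transform on the right is an isomorphism of even $C_0^\infty$ functions and preserves the radius of the support. Choose $b$ so that the integral is $-A(m)/(mf'_+)$, cut off at a small scale $r_0$. The exit angle is then $\sigma\alpha$ for small $m$. Since $A(m)/m=\O(m^2)$, scaling shows that the added curvature is $\O(r_0)$, on a disk of radius $\O(r_0)$. For $r_0\ll\delta$ the new $\Lambda$ keeps the stated properties.
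\end{proof}

\subsection{A horseshoe}\label{s:horseshoe}
Letters $a$ range over $\{-1,0,1\}$. Let $\sigma_{\pm1}=\theta$ and $\sigma_0=-\theta$, and let $\Lambda_a$ come from Lemma~\ref{l:telescope}. Take a smooth partition of unity $\chi_a$ on $\mathbb R$ with $\chi_{\pm1}=1$ for $\pm q\ge3/4$ and $\chi_{\pm1}=0$ for $\pm q\le1/4$. Take $q_*\in C_0^\infty(\mathbb R)$ with $q_*(q)=q$ for $|q|\le200$ and $q_*'\le1$. Consider the equation $\ddot q=F(t,q)$, of period $101$ in $t$, where
\[
F=\begin{cases}
\sum_a\Lambda_a(t)\chi_a(q)(q-a),&0\le t\le1/4,\\
\sum_a\Lambda_a(t)\chi_a\big(q/(100t)\big)q_*(q),&1/4\le t\le101.
\end{cases}
\]
For $|q|$ above an absolute constant the force never points inward, and it is nonzero once per period. Bounded orbits therefore stay below that constant. So do forward bounded orbits which start with $|q|\le11$.

As $\delta\to0$, the period map $(q,v)\mapsto(q',v')$, where $v=\dot q$, converges in $C^\infty_{\rm loc}$ to that of free motion with two kicks. The first kick, at $t=0$, is $\sum(\sigma_a^{-1}-1)\chi_a(q)(q-a)$. Its nonzero terms have the same sign, so its size is at least $\operatorname{dist}(q,\{-1,0,1\})/(2\theta)$. The second, at $t=1$, is $F_1=-q_*+\O(\theta)_{C^1}$.

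In this limit, if $q,v,q',v'$ are bounded by an absolute constant, then $q=a+\O(\theta)$ for some $a$. The position $\tilde q$ at $t=1$ satisfies
\[
q'+100q=101\tilde q+100F_1(\tilde q),
\]
and the right side has derivative at least $1/2$. If $|q'|\le11$, it follows that $\tilde q=100a+q'+\O(\theta)$. The orbit then stays well inside the tube
\[
\mathcal U_a=\{0\le t\le1+\delta,\ |q-a-99at|<\tfrac15+12t\}.
\]
The three tubes are disjoint, and on $\mathcal U_a$ the force is affine in $q$ with slope $\Lambda_a(t)$. On branch $a$ the limiting map is
\begin{equation}\label{e:baker}
v'=\sigma_av-(1-\sigma_a)a,\qquad q=a+\sigma_a(q'-100v'-a-v).
\end{equation}
Thus $(q,v')=(a,-a)+\O(\theta)$ as a $C^1$ function of $(q',v)$. All bounded orbits follow these three branches, as do all forward bounded orbits starting in $|q|,|v|\le11$. By compactness, these conclusions persist for small $\delta$, on a slightly smaller square.

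\subsection{The metric}
Let $V=-\int_0^qF\,dq$. On a bounded range of $q$, consider
\begin{equation}\label{e:paraxial}
dt^2+\epsilon^2(dq^2-2V\,dt^2).
\end{equation}
We insert a telescope in each tube. Let $q_0(t)$ solve the affine equation valid in $\mathcal U_a$. Pull back the metric of Lemma~\ref{l:telescope} by
\[
(t,q)\mapsto\big(t+\epsilon^2(\dot q_0q+e(t)),\ \epsilon(q-q_0)\big).
\]
The result is
\[
dt^2+\epsilon^2\Big(dq^2+\big(\Lambda_a(q-q_0)^2+2\ddot q_0q+\dot q_0^2+2\dot e\big)dt^2\Big)+\O(\epsilon^4).
\]
For a suitable function $e$, this is \eqref{e:paraxial} up to $\O(\epsilon^4)$.

Near the two ends of the tube, $V=0$, $q_0$ is linear and $\dot e=-\dot q_0^2/2$. There our map agrees with a Euclidean motion of the $(t,\epsilon q)$ plane, up to $\O(\epsilon^4)$ in the first component and $\O(\epsilon^3)$ in the second. Correct it by terms of these sizes so that it is exactly a Euclidean motion there. Glue the pullbacks to \eqref{e:paraxial} using cutoffs at the sides of the tubes. We obtain a metric $g_\Sigma$, equal to \eqref{e:paraxial} up to $\O(\epsilon^4)$. On branch $a$, the angle $\alpha$ of a geodesic with the $t$ axis at $t=0$ is transformed exactly by
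\begin{equation}\label{e:exact}
\alpha'=\sigma_a\alpha+\alpha_a,\qquad\alpha_a\text{ constant}.
\end{equation}

Now let $M=(\mathbb R/101\mathbb Z)_t\times\mathbb R^{n-1}_Q$, with $Q=(q,w)$. The variable $w$ is absent if $n=2$. Define $\omega$ by $e^{-101\omega}=\theta_1$. Let $G$ be a fixed unit vector in $\mathbb R^{n-2}$ times $\chi_2(t)\sum_aa\chi_a(q)$, where $\chi_2$ is a bump supported in $(0,\delta)$. For $|Q|\le R_1$, with $R_1$ large, put
\[
g=g_\Sigma+\epsilon^2|dw-(\omega w+\epsilon G)dt|^2.
\]
With $V_0=V-\omega^2|w|^2/2$ and $f_0=\omega|w|^2/2$, this reads
\begin{equation}\label{e:g}
g=dt^2+\epsilon^2\big(|dQ|^2-2V_0\,dt^2-2\,df_0\,dt+\O(\epsilon)_{C^\infty}\big).
\end{equation}

On $R_1\le|Q|\le2R_1$, cut off $f_0$ and the error term. Interpolate radially there from $V_0$ to $-C_3|Q|^2/2\le V_0$. Then $Q\cdot\nabla V_0\le0$ for $|Q|\ge R_1$, with strict inequality for some $t$. For $|Q|\ge2R_1$, in polar coordinates with $r=\epsilon|Q|$,
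\[
g=dr^2+r^2g_{\mathbb S^{n-2}}+(1+C_3r^2)\,dt^2.
\]
For $r\ge1$ change the two coefficients, keeping their derivatives positive, so that they eventually equal $\sinh^2r$ and $\cosh^2r$. Then $g$ has curvature $-1$ near infinity and is even in $\tilde x=e^{-r}$. A geodesic in $|Q|\ge2R_1$ with $\dot r\ge0$ escapes to infinity.

\begin{lemm}\label{l:example}
The trapped set of $g$ is hyperbolic and consists of two suspended full shifts on three letters, exchanged by time reversal. Moreover:
\begin{enumerate}
\item Each has a section $B\times B$, with $B$ of radius $10\epsilon$. The return maps form a contracting system with two vertices, three loops at each, $\gamma=C\theta_1$, and $\nabla S_e$ valued in $\frac15B\times\frac15B$. Every point of $\Gamma_-$ in a section returns by one of these branches.
\item After rescaling $B$ to a fixed ball, $S_e$ is as close as we wish in $C^\infty$ to a quadratic polynomial with $|\det\partial_x\partial_\eta S_e|=\theta\theta_1^{n-2}$. The return time is as close as we wish to $101$.
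\item Let $u=\dots b\bw$ and $u'=\dots b'\bw$, with $\bw$ of length $j$, and let $s,s'$ begin with $a,a'$. Then
\begin{equation}\label{e:theta}
\Theta(u,u';s,s')=\pm\epsilon^2\theta^j\big((a-a')(b-b')+\O(\theta)\big),
\end{equation}
where the sign depends only on $\bw$ and the vertex.
\item $K$ has pure dimension $2\nu_0+1$, and $\nu_*\le\nu$.
\end{enumerate}
\end{lemm}

\begin{proof}
By \eqref{e:g}, both $\epsilon^2g^{-1}$ and $\epsilon^{-2}\partial g$ converge in $C^\infty$ on $|Q|\le2R_1$ as $\epsilon\to0$. Hence so do the Christoffel symbols. The limiting geodesic equations are
\[
\ddot t=0,\qquad\ddot Q=-\dot t^2\nabla V_0.
\]
Orbits with $\dot t=0$ are straight lines and leave. On the other orbits $|Q|^2$ is convex while $|Q|\ge R_1$, so bounded orbits stay in $|Q|\le R_1$. They have $w=0$, and $q$ is as in \S\ref{s:horseshoe}.

The trapped and forward trapped sets are upper semicontinuous under perturbation of a flow on a compact region. The return map to $\{t=0\}$, for $\dot t>0$, converges to the product of the period map of \S\ref{s:horseshoe} and a linear map with eigenvalues $\theta_1^{\pm1}$. Use $(q,v)$ and eigencoordinates for the linear factor, all multiplied by $\epsilon$, as the limits of Darboux coordinates. Now (1) and (2) follow from \eqref{e:baker}, and (1) gives hyperbolicity and the coding. For $\dot t<0$, use time reversal and exchange $x$ with $\eta$ in $S_e$.

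Where $|Q|\le R_1$, forgetting $w$ is a Riemannian submersion onto $g_\Sigma$, so horizontal lifts of geodesics are geodesics. A trapped geodesic of $g_\Sigma$ with future $a_0a_1\dots$ has exactly one bounded horizontal lift. At $t=0$ it has
\begin{equation}\label{e:w}
w=w_0\sum_{l\ge0}a_l\theta_1^l,
\end{equation}
with a fixed vector $w_0\ne0$. These lifts realize every itinerary, so they exhaust $K$. The flow on $K$ is therefore conjugate, preserving time, to the trapped flow of $g_\Sigma$. We may compute $\Theta$ for $g_\Sigma$.

By \eqref{e:exact} the unstable leaves of $g_\Sigma$ are the lines $\alpha=\mathrm{const}$, and by \eqref{e:baker} $\alpha_a=\epsilon(-a+\O(\theta))$. So the angles of $u$ and $u'$ differ by $\pm\epsilon\theta^j(b-b'+\O(\theta))$. On a stable leaf beginning with $a$ we have $q=a+\O(\theta)$. The area form is $\epsilon\cos\alpha\,d\alpha\wedge dq$, which gives \eqref{e:theta} for $\dot t>0$. For $\dot t<0$, reverse time and apply the return map $j$ times. This yields a quadrilateral of the kind just treated, with $(a,a')$ and $(b,b')$ exchanged.

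By \eqref{e:theta}, fixing the last $j$ letters of the past gives $3^j$ rectangles on which $\Theta=\O(\theta^j)$. Hence $\nu_*\le\nu$.

By \eqref{e:exact} and preservation of area, the return map of $g_\Sigma$ stretches $q\cos\alpha$ along unstable leaves by exactly $\theta^{-1}$. Take two trapped points in a section whose pasts share exactly $j$ letters and whose futures share exactly $l$. Using \eqref{e:w} when $n\ge3$, their distance is comparable to $\theta^j+\theta_1^l$. So each section of $K$ is bi-Lipschitz to a product of self-similar Cantor sets of dimensions $\nu$ and $2\nu_0-\nu$. This proves (4).
\end{proof}

\section{Proof of the main lemma}\label{s:main}

Take the metric of \S\ref{s:examples}. Repeat the proof of Lemma~\ref{l:monodromy} with its two sections, $t_0=101$, $t_1=1$, and $\Pi_j=1$ near $\{|t|\le1/2,\ \tau=0,\ x,\xi\in B\}$. By Lemma~\ref{l:example}(1) we obtain \eqref{e:monodromy} for this system, with \eqref{e:symbol} valid on $B\times B$.

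Put $z_1=\frac i{202}\log(\theta\theta_1^{n-2})$ and $\mu=e^{-\Imag\zeta}$. By Lemma~\ref{l:example}(2), we may assume that $\log|b_e^0|$ is as close as we wish to $\log\mu$ in the rescaled $C^1$ norm, for $|\zeta|\le R_0$. Take $c=\epsilon^{-2}$, so that the assumption on $h$ becomes
\[
\varrho:=\epsilon^2\theta^k/h\in[1,2].
\]
Fix a small $\kappa\le e^{-2R_0}$, so that $\kappa^{1/2}\le\mu\le\kappa^{-1/2}$. Choose $\bar\nu$ so that $\gamma_1:=(2\gamma)^{1/5}\le\kappa^{21}$. Let $N$ be minimal with $\gamma_1^N\le h^2$. For small $h$ we then have $N>k+1$ and $\kappa^{-N}\le h^{-1/10}$.

\subsection{The transfer matrix}
Let $\mathbf0$ be the future $00\dots$, and normalize $\phi_u$ by $\Phi(\phi_u,\psi_{\mathbf0})=0$. Then $\G_a\phi_u=\phi_{ua}+\ell(u,a)$ for a constant $\ell(u,a)$. By \eqref{e:adj} and \eqref{e:area},
\begin{equation}\label{e:roof}
\ell(u,a)-\ell(u',a)=\Theta(u,u';a\mathbf0,\mathbf0).
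\end{equation}

The cutoffs $\chi$ equal $1$ at all critical points, so the weights $\beta$ do not vanish. Number the steps of $u$ backwards from $0$. Let $\beta_j$ be the weight at step $j$, and let $y_j$ be the composition of the maps $y$ over the preceding $j$ steps in this numbering. Define
\[
f_u(x)=\prod_{j\ge0}\frac{\beta_j(y_j(x))}{\beta_j(y_j(0))},\qquad\Psi_u=e^{i\phi_u/h}f_u.
\]
The $j$th factor is $1+\O((2\gamma)^{j/2})$ in $C^\infty$. If $u,u'$ share their last $l$ letters, their factors with $j\le l/2$ differ by $\O((2\gamma)^{l/4})$, by Lemma~\ref{l:wkb}(1). Hence
\begin{equation}\label{e:holder}
\phi_u-\phi_{u'},\ f_u-f_{u'}=\O(\gamma_1^l)\quad\text{in }C^\infty.
\end{equation}

By construction $\mathcal A_a^0f_u$ is a constant multiple of $f_{ua}$. Let $m(u,a)$ be that constant times $e^{i\ell(u,a)/h}$, so that $\M_a\Psi_u=m(u,a)\Psi_{ua}+\O(h)$. By Lemma~\ref{l:example}(2), $\mu/2\le|m|\le2\mu$. From \eqref{e:theta}, \eqref{e:roof} and \eqref{e:holder} we get, for large $k$,
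\begin{gather}
|m(u,a)-m(u',a)|\le C\mu\gamma_1^{j-k}\quad\text{if $u,u'$ share their last $j>k$ letters},\label{e:var}\\
m(\dots0b\bw,a)=m(\dots00\bw,a)\,e^{\pm i\varrho ab}(1+\O(\theta))\quad\text{if $\bw$ has length $k$}.\label{e:block}
\end{gather}
The constants depend only on $n$, because those of \eqref{e:holder} are multiplied by $\gamma_1^k\to0$.

Let $\mathcal W$ be the set of paths of length $N$, regarded as pasts by adding zeros on the left. For $\bv\in\mathcal W$, let $\bv^a$ be $\bv a$ without its first letter. Define $L$ on $\ell^1(\mathcal W)$ by
\[
L\mathbf1_\bv=\sum_am(\bv,a)\mathbf1_{\bv^a}.
\]
Identify $\mathbb C^{d_k}$ with $\ell^1$ of the paths of length $k+1$. Let $\iota:\mathbb C^{d_k}\to\ell^1(\mathcal W)$ add zeros on the left, and let $\pi$ sum over paths with given last $k+1$ letters. Put $L_0=\pi L\iota$ and $L_1=L-\iota L_0\pi$.

\begin{lemm}\label{l:dominant}
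With $C=C(n)$, we have $\|L_0\|\le C\mu$ and $\|L_0^{-1}\|\le C/\mu$. There is a norm with $\frac12\kappa^N\|g\|_1\le\|g\|_*\le\|g\|_1$ for which $\iota$ is an isometry, $\|\pi\|\le1$, and $\|L_1\|\le C\mu\kappa$.
\end{lemm}

\begin{proof}
For each $\bw$ of length $k$, the matrix $L_0$ maps the span of the three paths $b\bw$ to the span of the three paths $\bw a$. Each family of spans decomposes $\mathbb C^{d_k}$. By \eqref{e:block}, the block is a diagonal matrix with entries of size $\mu$ times $(e^{\pm i\varrho ab})_{a,b}+\O(\theta)$. This is, up to unimodular factors, a small perturbation of a Vandermonde matrix, uniformly invertible for $\varrho\in[1,2]$. The bounds on $L_0$ follow.

For a function $F$ on $\mathcal W$, let $\var_jF$ be its largest oscillation on a set of paths with the same last $j$ letters. Let $\|\cdot\|_*$ be dual to
\[
\|F\|=\max\Big(\sup|F|,\ \max_{j>k}\kappa^{k-j}\var_jF\Big).
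\]
Only the bound on $L_1$ needs proof. The projection $\Pi=(\iota\pi)^t$ satisfies $\sup|(1-\Pi)F|\le\var_{k+1}F\le\kappa\|F\|$, and $\var_j\Pi F=0$ for $j>k$. By \eqref{e:var}, for $j>k$,
\[
\var_jL^tF\le6\mu\var_{j+1}F+C\mu\gamma_1^{j-k}\sup|F|\le C\mu\kappa^{j-k+1}\|F\|.
\]
So both terms of $L_1^t=(1-\Pi)L^t+\Pi L^t(1-\Pi)$ have norm at most $C\mu\kappa$.
\end{proof}

\subsection{Proof of Lemma~\ref{l:main}(1)}
Let $\mathcal E=\ell^1(\mathcal W;C^\infty(B))$. It contains $\ell^1(\mathcal W)$ as the constant functions. Extend $\pi$ to $\mathcal E$ by first evaluating at $x=0$, and put $\SS g=\sum_\bv\Psi_\bv g_\bv$. By stationary phase and \eqref{e:holder} with $l=N$,
\[
\M\SS=\SS(\mathbf L+h\mathbf L'),\qquad
\mathbf L(f\mathbf1_\bv)=\sum_am(\bv,a)(f\circ y_{\bv,a})\mathbf1_{\bv^a},\qquad\mathbf L'=\O(1).
\]
Here $y_{\bv,a}$ solves \eqref{e:crit} for $\phi_\bv$ and the edge $a$.

The operator $\mathbf L-\iota L_0\pi$ acts on constants as $L_1$, and $\|L_1\|\le C\kappa^{1/2}$ in the norm of Lemma~\ref{l:dominant}. Modulo constants, its $j$th power is $\O((6\mu)^j(2\gamma)^{j/2})=\O(2^{-j})$ in each $C^m$, because the maps $y$ contract. Hence $H_0=(1-\mathbf L+\iota L_0\pi)^{-1}$ exists and is $\O(h^{-1/10})$. For a large $J$, put $H=H_0\sum_{j<2J}(h\mathbf L'H_0)^j$. Then
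\begin{equation}\label{e:H}
H\iota=(1-L_1)^{-1}\iota+\O(h^{1/2}).
\end{equation}
Let $Z_1$ be the operator from \S\ref{s:reduce} with $\T Z_1=E(1-\M)+\O(h^\infty)$. We get
\begin{equation}\label{e:almost}
\T Z_1\SS H=E\SS(1-\iota L_0\pi H)+\O(h^J).
\end{equation}

By Lemma~\ref{l:wkb}, $\M^{N+1}g$ is a superposition of Lagrangian states whose phases equal some $\phi_\bv$ up to a constant and an $\O(h^2)$ term. Thus $1\equiv E\M^{N+1}A=E\SS A_1$, where $A_1$ maps into $\mathcal E$ and is $\O(h^{-C})$ in every seminorm, with a single $C$. Combine this with \eqref{e:almost} and a Neumann series. We obtain an exact identity
\[
\T Z_2=1-E\SS\iota A_2,\qquad Z_2,A_2=\O(h^{-C}),
\]
with $C$ independent of $J$. Restrict \eqref{e:almost} to the range of $\iota$, and use this identity to remove the error. The result is
\begin{equation}\label{e:effective}
\begin{gathered}
\T Z_3=E\SS\iota D,\\
Z_3=Z_1\SS H\iota+\O(h^{J-C}),\qquad D=1-L_0\pi H\iota+\O(h^{J-C}).
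\end{gathered}
\end{equation}
All these operators are holomorphic in $z$. By \eqref{e:H} and Lemma~\ref{l:dominant}, $1-D=L_0(1+\O(\kappa^{1/2}))$. So $\|1-D\|\le C_0\mu$ and $\|(1-D)^{-1}\|\le C_0/\mu$, with $C_0=C_0(n)$. This proves (1).

\subsection{Proof of Lemma~\ref{l:main}(2)}
By \eqref{e:effective}, $\T^{-1}E\SS\iota=Z_3D^{-1}$. By the properties of degrees in \S\ref{s:proof}, it suffices to show that $Z_3(z)$ is injective for every $z$.

Suppose that $Z_3c_0=0$ with $\|c_0\|_1=1$, and put $g=\SS H\iota c_0$. Then $\R_WZ_1g=\O(h^{J-C})$ on compact sets. By its construction in \S\ref{s:reduce}, this function is the sum of
\[
\frac ih\int_0^{101}e^{-it(P-hz)/h}Eg\,dt,
\]
terms microlocalized in the parts $|t|<1$ of the boxes, and terms microlocalized away from $\Gamma_-$. In the part $1<t<2$ of box $j$, microlocally near $\Gamma_-$, it therefore equals
\[
ih^{-1}U_j^{-1}\big(e^{izt}\chi(hD_x)\chi(x)g_j\big).
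\]
So $\chi(hD_x)\chi(x)g=\O(h^{J-C})$ microlocally near $\Gamma_-$. Points which follow the branches for a large fixed number of steps lie in this neighborhood of $\Gamma_-$. Hence
\begin{equation}\label{e:tiny}
(\M_\bw g)(0)=\O(h^{J-C})\qquad\text{for all }\bw\in\mathcal W.
\end{equation}

On the other hand, let $g_0=(1-L_1)^{-1}\iota c_0$. By \eqref{e:H}, \eqref{e:holder} and Lemma~\ref{l:wkb}(2) with $C_1=\kappa^{-1}$,
\[
(\M_\bw g)(0)=\Psi_\bw(0)(L^Ng_0)_\bw+\O(h^{1/2}\kappa^{-N}),\qquad|\Psi_\bw(0)|=1.
\]
There are at most $\kappa^{-N}$ paths. With \eqref{e:tiny} and $J$ large, this gives $\|L^Ng_0\|_1=\O(h^{3/10})$.

Finally, $g_0$ lies in the cone $\|f\|_*\le2\|\pi f\|_1$, and $\|\pi g_0\|_1\ge1/2$. For $f$ in this cone, Lemma~\ref{l:dominant} gives
\[
Lf=\iota L_0\pi f+L_1f,\qquad\|L_1f\|_*\le C\kappa\|L_0\pi f\|_1.
\]
So $L$ preserves the cone, and $\|\pi Lf\|_1\ge C^{-1}\mu\|\pi f\|_1\ge\kappa\|\pi f\|_1$ there. Therefore $\|L^Ng_0\|_1\ge\kappa^N/2\ge h^{1/10}/2$, a contradiction. \qed

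\end{document}
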